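\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\title{The Prescribed Side Inscription Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every Jordan curve whose interior contains a disc of diameter $d$ inscribes a rectangle with a side of length exactly $\lambda$, for every $\lambda\in(0,d)$. It also inscribes an isosceles trapezoid, possibly flat, whose bases have any two prescribed lengths in $(0,d)$. The curve is only assumed to be continuous, and the bound $d$ is sharp. The proof uses generating functions to show that the perpendicular bisectors of the chords of a fixed length cannot be separated from an exact circle in the cylinder of lines.
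\end{abstract}

\section{Introduction}

Let $\gamma\subset\mathbb{C}$ be a Jordan curve and let $\Omega$ be its interior. We make no regularity assumption on $\gamma$; it may even have positive Lebesgue measure. Write $S^1=\mathbb{R}/2\pi\mathbb{Z}$.

\begin{defi}\label{def:adm}
A length $\lambda>0$ is admissible for $\gamma$ if there is a continuous loop $x\colon S^1\to\Omega$ with
\begin{equation}\label{eq:adm}
x(\alpha+\pi)-x(\alpha)=\lambda e^{i\alpha}
\end{equation}
for every $\alpha$.
\end{defi}

In other words, a needle of length $\lambda$ can be turned around, at constant angular speed, while its two ends stay in $\Omega$. If $\Omega$ contains a disc of diameter $d$, then every $\lambda<d$ is admissible.

The Toeplitz square peg problem, and its versions for rectangles and isosceles trapezoids, ask for an inscribed quadrilateral of prescribed shape. Greene and Lobb solved all three for smooth curves \cite{GL1,GL2}, and Asano and Ike solved the rectangular problem for rectifiable curves \cite{AI}; see \cite{Barber} for trapezoids in low regularity. For a continuous curve, the quadrilaterals inscribed in smooth approximations may collapse in the limit. Tao's periodic problems \cite{Tao}, settled by Hugelmeyer \cite{Hug}, Naseri Sadr \cite{NS} and Valerio \cite{Val}, avoid this difficulty because the vertices lie on curves with no common point.

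Much less is known for a single arbitrary Jordan curve. Vaughan proved that it inscribes some rectangle \cite{Mey}. Schwartz proved that all but at most four of its points are vertices of inscribed rectangles \cite{Sch}. Greene and Lobb recently proved that the angles between the diagonals of its inscribed rectangles form a set of positive measure \cite{GL3}. None of these statements lets one name a length or an angle of the rectangle in advance. We show that the length of a side can be named in advance.

\begin{thm}\label{thm:rect}
Let $\gamma$ be a Jordan curve, and let $\lambda$ be admissible for $\gamma$. Then $\gamma$ contains the four vertices of a nondegenerate rectangle that has a side of length $\lambda$.
\end{thm}

The rectangles inscribed in a generic smooth curve form a one-parameter family, so one cannot expect to prescribe a second quantity. The inscribed isosceles trapezoids form a two-parameter family, and for them we can prescribe two lengths. The two bases may even lie on unrelated curves.

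\begin{thm}\label{thm:trap}
Let $\gamma_1$ and $\gamma_2$ be Jordan curves, and let $\lambda_j$ be admissible for $\gamma_j$. Then there are a chord of $\gamma_1$ of length $\lambda_1$ and a chord of $\gamma_2$ of length $\lambda_2$ with the same perpendicular bisector.
\end{thm}

If $\lambda_1\neq\lambda_2$, the endpoints of these chords are four distinct points. They are the vertices of an isosceles trapezoid, which we call \emph{flat} if they are collinear.

\begin{cor}\label{cor:main}
Suppose the interior of a Jordan curve $\gamma$ contains an open disc of diameter $d$, or is convex with minimal width $d$. Then $\gamma$ inscribes
\begin{enumerate}
\item a nondegenerate rectangle with a side of length $\lambda$, for every $\lambda\in(0,d)$;
\item a possibly flat isosceles trapezoid with bases of lengths $\lambda_1$ and $\lambda_2$, for all distinct $\lambda_1,\lambda_2\in(0,d)$.
\end{enumerate}
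\end{cor}

\begin{rem}
The bound $d$ is sharp. A circle of diameter $d$, and more generally a curve of constant width $d$, has no chord longer than $d$. It therefore inscribes no rectangle with a side of length $d$ or more.
\end{rem}

\begin{rem}
We do not prescribe the aspect ratio, so these results do not settle the square peg problem. We also do not know whether flat trapezoids can be excluded when $\lambda_1\ne\lambda_2$.
\end{rem}

The closest earlier result is Schwartz's trichotomy \cite{Sch}, which produces a connected family of rectangles in every Jordan curve. In two of its three cases this family has members with an arbitrarily short side, and the intermediate value theorem then gives an interval of side lengths starting at $0$. In the remaining case the rectangles have uniformly large area, and no such conclusion follows. Schwartz's argument rests on the parity of the number of inscribed squares, and it does not apply to unequal bases or to two curves. Our proof is independent of his.

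Following Vaughan, we send each chord to a point of an auxiliary space in such a way that double points are rectangles. We use only the chords of length $\lambda$, and we send each of them to its perpendicular bisector, which is a point of a cylinder. For a smooth curve, a loop of such chords is sent to a loop of signed area zero. This is a form of the area identity behind Holditch's theorem and the arguments of Karasev \cite{Kar} and Tao \cite{Tao}. The identity does not pass to continuous curves. As in \cite{Hug,NS}, we replace it with a Lagrangian intersection property, which does. Finally, we attach an integer to each chord, and this integer prevents the rectangle from collapsing.

In Section \ref{sec:setting} we introduce the cylinder of lines. Section \ref{sec:gf} recalls what we need about generating functions, and Section \ref{sec:chords} constructs generating functions for the bisectors. The type of a chord is defined in Section \ref{sec:type}. In Section \ref{sec:main} we prove the main theorems, bound the second side of the rectangle from below, and give a version for four curves.

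\section{Symplectic Setting}\label{sec:setting}

For $a,b\in\mathbb{C}$, put $\langle a,b\rangle=\operatorname{Re}(\bar ab)$ and $a\times b=\operatorname{Im}(\bar ab)$, so that $a\times(ib)=\langle a,b\rangle$. Let
\[
Y=T^*S^1=S^1\times\mathbb{R},
\]
with coordinates $(\alpha,p)$ and Liouville form $p\,d\alpha$. The point $(\alpha,p)$ stands for the line $\{z:\langle z,e^{i\alpha}\rangle=p\}$, co-oriented by $e^{i\alpha}$. Reversing the co-orientation gives the involution
\[
\iota(\alpha,p)=(\alpha+\pi,-p).
\]

For Jordan curves $\gamma,\gamma'$ and $\lambda>0$, consider the compact set of chords
\[
Z_\lambda(\gamma,\gamma')=\{(z,w)\in\gamma\times\gamma' : |w-z|=\lambda\},
\]
and write $Z_\lambda(\gamma)=Z_\lambda(\gamma,\gamma)$. The perpendicular bisector of a chord is given by the continuous map
\begin{equation}\label{eq:b}
b(z,w)=\Big(\alpha,\ \Big\langle\frac{z+w}{2},e^{i\alpha}\Big\rangle\Big),\qquad\text{where } w-z=|w-z|\,e^{i\alpha}.
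\end{equation}
It satisfies $b(w,z)=\iota(b(z,w))$.

\begin{lem}\label{lem:rect}
If two distinct elements $(z,w)$ and $(\tilde z,\tilde w)$ of $Z_\lambda(\gamma)$ have the same image under $b$, then $z,w,\tilde w,\tilde z$ are the vertices of a nondegenerate rectangle with a side of length $\lambda$.
\end{lem}

\begin{proof}
We have $w-z=\tilde w-\tilde z=\lambda e^{i\alpha}$, so $\tilde z-z=\tilde w-w$. This vector is nonzero because the chords are distinct. It is also the difference of their midpoints, so it is orthogonal to $e^{i\alpha}$ by \eqref{eq:b}.
\end{proof}

An \emph{exact circle} is a smoothly embedded, noncontractible circle $\Sigma\subset Y$ with $\int_\Sigma p\,d\alpha=0$.

\begin{lem}\label{lem:sep}
Let $X\subset Y$ be compact with $X\cap\iota(X)=\emptyset$. Then some exact circle is disjoint from $X\cup\iota(X)$.
\end{lem}

\begin{proof}
Choose $R>0$ with $X\subset\{|p|<R\}$. The closed set $C=X\cup\{p\geq R\}$ is disjoint from $\iota(C)$, so there is a smooth function $g$ equal to $1$ on $C$ and to $0$ on $\iota(C)$. Put
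\[
f=g-g\circ\iota+c_1\cos\alpha+c_2\sin\alpha .
\]
Since $\cos\alpha$ and $\sin\alpha$ never vanish together, parametric transversality gives constants with $|c_1|+|c_2|<1$ for which $0$ is a regular value of $f$. We have $f\circ\iota=-f$, with $f>0$ on $C$ and $f<0$ on $\iota(C)$. Hence $f^{-1}(0)$ is a finite union of disjoint embedded circles, invariant under $\iota$ and disjoint from $X\cup\iota(X)$.

A generic line $\{\alpha\}\times\mathbb{R}$ crosses $f^{-1}(0)$ an odd number of times, because $f$ has opposite signs at its two ends. It crosses each contractible component an even number of times. It crosses each noncontractible component an odd number of times, since such a component generates $H_1(Y)$. The number of noncontractible components is therefore odd, and the involution $\iota$ preserves one of them, say $\Sigma$.

The map $\iota$ acts trivially on $H_1(Y)$, so it preserves the orientation of $\Sigma$. Since $\iota^*(p\,d\alpha)=-p\,d\alpha$, we get $\int_\Sigma p\,d\alpha=-\int_\Sigma p\,d\alpha=0$.
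\end{proof}

\section{Generating Functions}\label{sec:gf}

Let $M$ be a closed manifold. We call a smooth function $S\colon M\times\mathbb{R}^N\to\mathbb{R}$ \emph{quadratic at infinity} if $\partial_\xi\big(S(q,\xi)-Q(\xi)\big)$ is bounded for some nondegenerate quadratic form $Q$ on $\mathbb{R}^N$. This property is preserved when we multiply by a nonzero constant, add a function on $M$, or add two such functions with separate variables $\xi$.

We use the following theorem of Sikorav \cite{Sik}, which builds on his work with Laudenbach \cite{LS}.

\begin{thm}\label{thm:sik}
If $L\subset T^*M$ is the image of the zero section under a compactly supported Hamiltonian isotopy, then there is a function $S\colon M\times\mathbb{R}^N\to\mathbb{R}$, quadratic at infinity, with
\[
L=\{(q,\partial_qS(q,\xi)) : \partial_\xi S(q,\xi)=0\}.
\]
\end{thm}

Recall that a Lagrangian embedding is \emph{exact} if it pulls the Liouville form back to an exact form. A smooth isotopy through exact Lagrangian embeddings of a closed manifold is induced, up to reparametrization, by a compactly supported Hamiltonian isotopy \cite{MS}. So Theorem \ref{thm:sik} applies to every Lagrangian joined to the zero section by such an isotopy.

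In particular, it applies to every exact circle $\Sigma\subset Y$. Indeed, $\Sigma$ is smoothly isotopic to the zero section through embedded circles, and we can translate each of these in the $p$ direction to make it exact.

Let $F$ be a closed manifold, possibly a point, and let $\Psi\colon S^1\times F\times\mathbb{R}^N\to\mathbb{R}$ be quadratic at infinity. Denoting its variables by $(\alpha,\varphi,\xi)$, we define
\[
\Lambda(\Psi)=\{(\alpha,\partial_\alpha\Psi) : \partial_\varphi\Psi=0,\ \partial_\xi\Psi=0\}\subset Y .
\]

\begin{defi}
A compact set $X\subset Y$ is generated if every neighborhood of $X$ contains a set of the form $\Lambda(\Psi)$.
\end{defi}

By the discussion above, every exact circle is generated.

\begin{prop}\label{prop:meet}
Any two generated subsets of $Y$ intersect.
\end{prop}

\begin{proof}
We first recall why a function $S$ on $M\times\mathbb{R}^N$ that is quadratic at infinity has a critical point. After a linear change of coordinates, $Q=|\xi_+|^2-|\xi_-|^2$. Consider the negative gradient flow of $S$ for a product metric, and the compact block
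\[
B=M\times\{|\xi_+|\leq R\}\times\{|\xi_-|\leq R\}.
\]
For large $R$, the quantity $|\xi_+|$ strictly decreases along the flow where it equals $R$, and $|\xi_-|$ strictly increases where it equals $R$. If $S$ had no critical point, every trajectory starting in $B$ would leave $B$. It would leave through $\{|\xi_-|=R\}$, at a time depending continuously on the starting point. This would retract the ball $\{|\xi_-|\leq R\}$ onto its boundary, which is impossible.

Now suppose that $X_1$ and $X_2$ are generated and disjoint. They have disjoint neighborhoods, so there are functions $\Psi_1,\Psi_2$ with $\Lambda(\Psi_1)\cap\Lambda(\Psi_2)=\emptyset$. The function
\[
\Psi_1(\alpha,\varphi_1,\xi_1)-\Psi_2(\alpha,\varphi_2,\xi_2)
\]
is quadratic at infinity over the closed manifold $S^1\times F_1\times F_2$, so it has a critical point. There the derivatives of $\Psi_j$ in $\varphi_j$ and $\xi_j$ vanish, and $\partial_\alpha\Psi_1=\partial_\alpha\Psi_2$. This gives a point of $\Lambda(\Psi_1)\cap\Lambda(\Psi_2)$, a contradiction.
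\end{proof}

\section{Jordan Curves and Generated Sets}\label{sec:chords}

A smooth Jordan curve is not exact in the plane. In polar coordinates about an interior point, however, it becomes an exact circle in a cylinder. We let this interior point move along a loop. A dot denotes differentiation in $\alpha$.

\begin{lem}\label{lem:torus}
Let $\gamma$ be a smooth Jordan curve whose interior $\Omega$ has area $A$, and let $x\colon S^1\to\Omega$ be a smooth loop. Define $j_x\colon\gamma\times S^1\to T^*(S^1\times S^1)$ by $j_x(z,\alpha)=(\alpha,\varphi,p_\alpha,p_\varphi)$, where
\begin{equation}\label{eq:torus}
\varphi=\arg(z-x),\qquad p_\varphi=\frac{|z-x|^2}{2}-\frac{A}{2\pi},\qquad p_\alpha=z\times\dot x-\frac12\,x\times\dot x
\end{equation}
and $x=x(\alpha)$. Then there is a function $S(\alpha,\varphi,\xi)$, quadratic at infinity, such that the image of $j_x$ is
\[
\{(\alpha,\varphi,\partial_\alpha S,\partial_\varphi S) : \partial_\xi S=0\}.
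\]
\end{lem}

\begin{proof}
The point $z$ is recovered smoothly from $(\alpha,\varphi,p_\varphi)$, so $j_x$ is an embedding. We compute
\begin{align*}
\frac{|z-x|^2}{2}\,d\varphi&=\frac12\,(z-x)\times(dz-dx)\\
&=\frac12\,z\times dz-z\times dx+\frac12\,x\times dx-\frac12\,d(x\times z).
\end{align*}
Since $dx=\dot x\,d\alpha$, it follows that
\[
j_x^*(p_\alpha\,d\alpha+p_\varphi\,d\varphi)=\frac12\,z\times dz-\frac{A}{2\pi}\,d\varphi-\frac12\,d(x\times z).
\]
This form is closed on $\gamma\times S^1$, because $z\times dz$ is pulled back from the one-dimensional manifold $\gamma$. Orient $\gamma$ counterclockwise. The period of the form over $\gamma\times\{\alpha\}$ is $A-A=0$. Its period over $\{z\}\times S^1$ is $-A$ times the winding number of $x$ about $z$. This vanishes as well, because $x$ is contractible in $\Omega$ and $z\notin\Omega$. Hence $j_x$ is an exact Lagrangian embedding.

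This holds for every smooth loop in $\Omega$. Contracting $x$ smoothly in $\Omega$ to a constant loop $x_0$ therefore gives an isotopy through exact Lagrangian embeddings. For the constant loop we have $p_\alpha=0$, and the image is the product of the zero section of $T^*S^1$ with the curve
\[
\Big\{\Big(\arg(z-x_0),\ \frac{|z-x_0|^2}{2}-\frac{A}{2\pi}\Big) : z\in\gamma\Big\}\subset T^*S^1 .
\]
This curve is an exact circle, so it is joined to the zero section through exact circles. Theorem \ref{thm:sik} now applies.
\end{proof}

\begin{prop}\label{prop:gen}
Let $\gamma,\gamma'$ be Jordan curves whose interiors $\Omega,\Omega'$ have the same area, and let $\lambda>0$. Suppose there is a continuous loop $x\colon S^1\to\Omega$ with $x(\alpha)+\lambda e^{i\alpha}\in\Omega'$ for every $\alpha$. Then $b(Z_\lambda(\gamma,\gamma'))$ is generated.
\end{prop}

\begin{proof}
The conditions on $x$ are open in the uniform topology, so we may assume that $x$ is smooth. Put $v=\lambda e^{i\alpha}$ and $y=x+v$.

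Suppose first that both curves are smooth. Apply Lemma \ref{lem:torus} to $(\gamma,x)$ and to $(\gamma',y)$, and call the resulting functions $S$ and $S'$. Define
\[
\Psi(\alpha,\varphi,\xi,\xi')=\frac1\lambda\Big(S'(\alpha,\varphi,\xi')-S(\alpha,\varphi,\xi)-\frac12\,v\times x\Big).
\]
This function is quadratic at infinity. Consider a point at which its derivatives in $\xi$, $\xi'$ and $\varphi$ vanish. The first two conditions give points $z\in\gamma$ and $w\in\gamma'$ with
\[
j_x(z,\alpha)=(\alpha,\varphi,\partial_\alpha S,\partial_\varphi S),\qquad j_y(w,\alpha)=(\alpha,\varphi,\partial_\alpha S',\partial_\varphi S').
\]
In particular, $z-x$ and $w-y$ have the same argument. Since the two areas agree, the condition $\partial_\varphi\Psi=0$ says that they have the same modulus. Hence $z-x=w-y$, that is, $w-z=v$, and $(z,w)\in Z_\lambda(\gamma,\gamma')$.

Let $m=w-v/2$ be the midpoint of this chord. By \eqref{eq:torus},
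\begin{align*}
\partial_\alpha S'-\partial_\alpha S
&=w\times(\dot x+\dot v)-z\times\dot x-\frac12\big(x\times\dot v+v\times\dot x+v\times\dot v\big)\\
&=m\times\dot v+\frac12\big(v\times\dot x+\dot v\times x\big).
\end{align*}
The last term is the derivative of $\frac12\,v\times x$. Since $\dot v=i\lambda e^{i\alpha}$, we get $\partial_\alpha\Psi=\langle m,e^{i\alpha}\rangle$. This proves
\begin{equation}\label{eq:incl}
\Lambda(\Psi)\subset b(Z_\lambda(\gamma,\gamma')).
\end{equation}

Now let the curves be arbitrary. Choose Riemann maps from the unit disc onto $\Omega$ and $\Omega'$. The images of the circles centered at $0$ are smooth Jordan curves. The areas they enclose increase continuously from $0$ to the common area of $\Omega$ and $\Omega'$. Among them we can therefore choose curves $\gamma_n$ and $\gamma_n'$ that enclose equal areas and whose interiors exhaust $\Omega$ and $\Omega'$. For large $n$ these interiors contain the loops $x$ and $y$, respectively, so \eqref{eq:incl} holds for $(\gamma_n,\gamma_n')$ and some function $\Psi_n$.

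Every sequence of chords $(z_n,w_n)\in Z_\lambda(\gamma_n,\gamma_n')$ is bounded, and all its limit points lie in $Z_\lambda(\gamma,\gamma')$. Since $b$ is continuous, every neighborhood of $b(Z_\lambda(\gamma,\gamma'))$ contains $\Lambda(\Psi_n)$ for large $n$.
\end{proof}

\begin{cor}\label{cor:gen}
If $\lambda$ is admissible for a Jordan curve $\gamma$, then $b(Z_\lambda(\gamma))$ is generated.
\end{cor}

\begin{proof}
By \eqref{eq:adm}, we have $x(\alpha)+\lambda e^{i\alpha}=x(\alpha+\pi)\in\Omega$. Apply Proposition \ref{prop:gen} with $\gamma'=\gamma$.
\end{proof}

\section{The Type of a Chord}\label{sec:type}

Let $\lambda$ be admissible for $\gamma$, and fix a loop $x$ as in Definition \ref{def:adm}. Parametrize the curve counterclockwise by a continuous map $\gamma\colon\mathbb{R}\to\mathbb{C}$ of period $1$ that is injective on $[0,1)$. Since $\mathbb{R}\times\Omega$ is simply connected, there is a continuous branch $a\colon\mathbb{R}\times\Omega\to\mathbb{R}$ of the argument
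\[
a(t,q)=\arg(\gamma(t)-q).
\]
It satisfies $a(t+1,q)=a(t,q)+2\pi$.

Take $(z,w)\in Z_\lambda(\gamma)$ with $w-z=\lambda e^{i\alpha}$. Write $z=\gamma(s)$ and $w=\gamma(t)$ with $s<t<s+1$. We define the \emph{type} of the chord by
\begin{equation}\label{eq:type}
k(z,w)=\frac{a\big(t,x(\alpha+\pi)\big)-a\big(s,x(\alpha)\big)}{2\pi}.
\end{equation}
The pair $(s,t)$ is unique up to adding the same integer to both entries, so $k$ is well defined.

\begin{lem}\label{lem:type}
The type is a continuous function $k\colon Z_\lambda(\gamma)\to\mathbb{Z}$, and
\[
k(z,w)+k(w,z)=1 .
\]
\end{lem}

\begin{proof}
Equation \eqref{eq:adm} gives
\begin{equation}\label{eq:same}
w-x(\alpha+\pi)=z-x(\alpha).
\end{equation}
So the two terms in the numerator of \eqref{eq:type} are arguments of the same complex number, and $k$ is an integer. The parametrization induces a homeomorphism from $\mathbb{R}/\mathbb{Z}$ onto the curve, and $z\neq w$ on $Z_\lambda(\gamma)$. Hence $s$ and $t$ can locally be chosen to depend continuously on $(z,w)$, and $k$ is continuous.

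The reversed chord has direction $\alpha+\pi$ and parameters $(t,s+1)$. Therefore
\[
2\pi k(w,z)=a\big(s+1,x(\alpha)\big)-a\big(t,x(\alpha+\pi)\big)=2\pi-2\pi k(z,w). \qedhere
\]
\end{proof}

\section{The Prescribed Side Inscription Theorem}\label{sec:main}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rect}}]
By Lemma \ref{lem:type}, the set $Z_\lambda(\gamma)$ is the disjoint union of the compact sets
\[
Z_0=\{k\leq0\},\qquad Z_1=\{k\geq1\},
\]
and reversing chords exchanges them. Put $X=b(Z_0)$. Then $\iota(X)=b(Z_1)$, and
\[
b(Z_\lambda(\gamma))=X\cup\iota(X).
\]
Suppose $X\cap\iota(X)=\emptyset$. By Lemma \ref{lem:sep}, there is an exact circle $\Sigma$ disjoint from $b(Z_\lambda(\gamma))$. But $\Sigma$ is generated, and so is $b(Z_\lambda(\gamma))$ by Corollary \ref{cor:gen}. This contradicts Proposition \ref{prop:meet}.

Hence a chord in $Z_0$ and a chord in $Z_1$ have the same image under $b$. They are distinct because their types differ. Lemma \ref{lem:rect} gives the required rectangle.
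\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:trap}}]
The sets $b(Z_{\lambda_1}(\gamma_1))$ and $b(Z_{\lambda_2}(\gamma_2))$ are generated by Corollary \ref{cor:gen}, so they intersect by Proposition \ref{prop:meet}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:main}}]
By Theorems \ref{thm:rect} and \ref{thm:trap}, it is enough to check that every $\lambda<d$ is admissible. For this we need a continuous $\pi$-periodic function $o$ with
\begin{equation}\label{eq:center}
o(\alpha)\pm\tfrac{\lambda}{2}e^{i\alpha}\in\Omega
\end{equation}
for every $\alpha$, since then $x(\alpha)=o(\alpha)-\frac{\lambda}{2}e^{i\alpha}$ satisfies \eqref{eq:adm}. If $\Omega$ contains an open disc of diameter $d$, we take $o$ to be its center.

Suppose instead that $\Omega$ is convex with minimal width $d$. The open convex set $\Omega-\Omega$ has support function at least $d$ on unit vectors, so it contains every vector of length $\lambda$. Thus \eqref{eq:center} can be solved for each fixed $\alpha$. The set of solutions is convex, and each solution also works for all nearby $\alpha$. A partition of unity on $\mathbb{R}/\pi\mathbb{Z}$ now produces $o$.
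\end{proof}

The two long or short sides of length $\lambda$ in our rectangle have different types, and this bounds its other side from below. For $0<\varepsilon\leq\frac12\operatorname{diam}\gamma$, let $\eta_\gamma(\varepsilon)$ be the infimum of $|z-\tilde z|$ over the pairs of points that divide $\gamma$ into two arcs, both of diameter at least $\varepsilon$. This number is positive, because the parametrization of $\gamma$ by $\mathbb{R}/\mathbb{Z}$ and its inverse are uniformly continuous.

\begin{cor}
Suppose the interior of a Jordan curve $\gamma$ contains an open disc of diameter $d$, and let $0<\lambda<d$. Then $\gamma$ inscribes a rectangle with sides $\lambda$ and $h$, where
\[
h\geq\eta_\gamma(\varepsilon),\qquad \varepsilon=\tfrac12\min(\lambda,d-\lambda).
\]
\end{cor}

\begin{proof}
Let $o$ be the center of the disc and take $x(\alpha)=o-\frac\lambda2e^{i\alpha}$. This loop stays at distance at least $\varepsilon$ from $\gamma$. The proof of Theorem \ref{thm:rect} gives chords $(z,w)$ and $(\tilde z,\tilde w)$ of different types with the same image $(\alpha,p)$ under $b$. Put $h=|\tilde z-z|=|\tilde w-w|$.

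Suppose $h<\eta_\gamma(\varepsilon)$. Then $z$ is joined to $\tilde z$, and $w$ to $\tilde w$, by arcs of $\gamma$ of diameter less than $\varepsilon$. These arcs are disjoint because $2\varepsilon\leq\lambda$. So the inequalities $s<t<s+1$ persist as we slide the two parameters along them.

The first arc lies in a disc that avoids $x(\alpha)$. The change of $a(s,x(\alpha))$ along it is therefore the principal argument of $(\tilde z-x(\alpha))/(z-x(\alpha))$. In the same way, the change of $a(t,x(\alpha+\pi))$ along the second arc is the principal argument of $(\tilde w-x(\alpha+\pi))/(w-x(\alpha+\pi))$. These two quotients are equal by \eqref{eq:same}. Hence the two chords have the same type, a contradiction.
\end{proof}

We end with a statement for four closed curves. Its area hypothesis is the case of the area relation of \cite{NS} in which both terms vanish.

\begin{thm}
Let $\gamma_1,\dots,\gamma_4$ be Jordan curves with interiors $\Omega_1,\dots,\Omega_4$, and suppose
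\[
\operatorname{Area}(\Omega_1)=\operatorname{Area}(\Omega_2),\qquad\operatorname{Area}(\Omega_3)=\operatorname{Area}(\Omega_4).
\]
Suppose also that $\Omega_1\cap\Omega_2$ contains a closed disc of diameter $\lambda_1>0$, and that $\Omega_3\cap\Omega_4$ contains a closed disc of diameter $\lambda_2>0$. Then there are points $z_j\in\gamma_j$ and an angle $\alpha$ such that
\[
z_2-z_1=\lambda_1e^{i\alpha},\qquad z_4-z_3=\lambda_2e^{i\alpha},
\]
and the segments $z_1z_2$ and $z_3z_4$ have the same perpendicular bisector.
\end{thm}

\begin{proof}
Let $o_1$ and $o_2$ be the centers of the two discs. Apply Proposition \ref{prop:gen} with the loops $o_j-\frac{\lambda_j}{2}e^{i\alpha}$. It shows that $b(Z_{\lambda_1}(\gamma_1,\gamma_2))$ and $b(Z_{\lambda_2}(\gamma_3,\gamma_4))$ are generated, and they intersect by Proposition \ref{prop:meet}.
\end{proof}

\end{document}
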